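\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bu}{\mathbf u}
\newcommand{\ee}{\mathbf e}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Prime values of a sparse cubic sequence]{Prime values of a sparse cubic sequence:\\ an asymptotic formula and a wider range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
X. Li determined the order of magnitude of the number of primes $x^3+2y^3$ with $x\asymp X$ and $y\asymp X^{1-\gamma}$, for $\gamma<5/67$. We prove the conjectured asymptotic formula for $\gamma<1/8$, and obtain the order of magnitude for $\gamma<1/3$. On the Riemann Hypothesis for Hecke $L$-functions, the asymptotic formula holds for $\gamma<1/2$.
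\end{abstract}
\maketitle

\section{Introduction}
Few thin polynomial sequences are known to contain infinitely many primes. Say that a sequence has exponential density $\lambda$ if it has $x^{\lambda+o(1)}$ terms up to $x$. Friedlander and Iwaniec \cite{FI} counted the primes $a^2+b^4$, where the density is $3/4$. Heath-Brown \cite{HB} counted the primes $x^3+2y^3$, where it is $2/3$. His theorem was extended to other cubic forms by Heath-Brown and Moroz \cite{HBM}, and to incomplete norm forms by Maynard \cite{May}.

Li \cite{Li} went below $2/3$ by making $y$ small. Put $Y=X^{1-\gamma}$ and
\[
\pi(X,Y,\eta)=\#\{(x,y)\in\Z^2: X<x\le X(1+\eta),\ Y<y\le Y(1+\eta),\ x^3+2y^3\text{ prime}\}.
\]
Li proved that $\pi(X,Y,\eta)\asymp\eta^2XY/\log X$ for $0<\gamma<5/67$, with $\eta$ a certain negative power of $\log X$. The argument discards some ranges in the sieve, and so gives no asymptotic formula for any $\gamma>0$. The conjectured formula involves the constant
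\[
\sigma_0=\prod_p\Big(1-\frac{\nu_p-1}{p}\Big),\qquad \nu_p=\#\{x\bmod p:x^3\equiv2\}.
\]
We prove this formula, in a range which contains Li's.

\begin{thm}\label{thm1}
Let $0<\gamma<1/8$ and $A>0$. Uniformly for $0<\eta\le1$,
\begin{equation}\label{asymp}
\pi(X,Y,\eta)=\frac{\sigma_0\eta Y}{3}\int_X^{X(1+\eta)}\frac{dx}{\log x}+O_{\gamma,A}\Big(\frac{XY}{(\log X)^A}\Big).
\end{equation}
\end{thm}

For the order of magnitude we can go much further.

\begin{thm}\label{thm2}
Let $0<\gamma<1/3$ and $B_0>0$. For large $X$ and $(\log X)^{-B_0}\le\eta\le1$,
\[
\frac1{50}\cdot\frac{\sigma_0\eta^2XY}{3\log X}\le\pi(X,Y,\eta)\ll\frac{\eta^2XY}{\log X}.
\]
In particular, for each $\epsilon>0$ there are infinitely many primes $x^3+2y^3$ with $0<y\le x^{2/3+\epsilon}$.
\end{thm}

The limiting densities in these theorems are $5/8$ and $5/9$, against $43/67$ in \cite{Li}. One would like to have \eqref{asymp} for all $\gamma<1/2$, that is, down to the density of $n^2+1$. We can prove this only conditionally.

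\begin{thm}\label{thm3}
Assume the Riemann Hypothesis for the $L$-functions of all Hecke Gr\"ossencharacters of $\mathbb Q(\sqrt[3]2)$. Then \eqref{asymp} holds for $0<\gamma<1/2$.
\end{thm}

There are three main differences from \cite{Li}. First, we obtain a Type II estimate for norms between $X^{1+\gamma}$ and $X^{2-\gamma}$, with no gap in the middle. Li showed that the bilinear sum lives on a narrow region. We cut it into pieces which become balls after a linear change of variables, and apply Heath-Brown's argument \cite{HB} to the resulting lattices.

Second, Type I and Type II estimates say nothing about products of three ideals of norm near $X$. This is the obstacle to an asymptotic formula. We remove it with a Type III estimate, which is the main new ingredient. It uses the delta method, Poisson summation over $\mathbb Q(\sqrt[3]2)$, and a large sieve inequality that exploits homogeneity.

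Third, the main term requires primes in a thin box in the field. The relevant Gr\"ossencharacters form a family whose size is only the square root of the conductor. We prove a fourth moment estimate for this family, which suffices for $\gamma<1/3$.

\section{Notation and outline of the proof}
We write $F\la G$ if $F\ll_\epsilon X^\epsilon G$ for every $\epsilon>0$. A quantity is \emph{negligible} if it is $O(X^{-A})$ for every $A$, and we drop such quantities freely. The Ramanujan sum is $r_c$. Letters not fixed in this section have a meaning local to each section.

Let $\vt=\sqrt[3]2$, $K=\mathbb Q(\vt)$ and $K_\infty=K\otimes\mathbb R$. The ring of integers $\cO=\Z[\vt]$ has class number one. We write $n=x+y\vt+z\vt^2$, regard $x,y,z$ as linear functions on $K_\infty$, and put
\[
\ee(n)=e(z(n)),\qquad dn=dx\,dy\,dz,\qquad d^\times n=dn/|Nn|.
\]
The lattice $\cO$ is self-dual for the pairing $z(\alpha\beta)=x_\alpha z_\beta+y_\alpha y_\beta+z_\alpha x_\beta$. The \emph{content} of a lattice vector or ideal is the largest integer dividing it. A \emph{block} at $t_0$ is the product of $t_0$ and a fixed compact subset of $K_\infty^*$. An ideal of norm $\asymp M$ has a generator in a block at $M^{1/3}$; we call it balanced. Let
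\[
\cP(\epsilon_1,\epsilon_2)=\{|x|\le1,\ |y|\le\epsilon_1,\ |z|\le\epsilon_2\}.
\]
If $\epsilon_1^2\ll\epsilon_2\ll\epsilon_1\ll1$ then, up to bounded dilation, this box is closed under products and under inversion of elements of norm $\gg1$.

Put $\delta=Y/X$, $Q=\delta X^{1/2}$ and $P=X^3/8$. Let $w_1,w_2\ge0$ be supported in $[1/2,3]$, with $w_i\ll1$ and $w_i^{(j)}\ll(\log X)^{O_j(1)}$. Let $w_3$ be a fixed smooth function, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Set
\[
W(n)=w_1(x/X)w_2(y/Y)w_3(z/Q^2),\qquad \mathcal W=XY\int w_1\int w_2 .
\]
For $1\le Z'\ll Q^2$, a \emph{weight of width $Z'$} is a function $\Phi$, supported where $W$ is, such that
\[
\partial_x^i\partial_y^j\partial_z^k\Phi\la X^{-i}Y^{-j}Z'^{-1-k}(1+|z|/Z')^{-A}\qquad\text{for all }i,j,k,A.
\]
The invariant vector fields on $K_\infty^*$ in the directions $1,\vt,\vt^2$ are
\[
D_0=x\partial_x+y\partial_y+z\partial_z,\quad D_1=2z\partial_x+x\partial_y+y\partial_z,\quad D_2=2y\partial_x+2z\partial_y+x\partial_z .
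\]
The operators $D_0$, $(Z'/Y)D_1$ and $(Z'/X)D_2$ preserve weights of width $Z'$. A unitary character $\chi$ of $K_\infty^*$ has a \emph{frequency} $\tau\in K_\infty$, defined by $\chi(\exp v)=\ee(\tau v)$. It follows that $\tilde\Phi(\chi)=\int\Phi\bar\chi\,d^\times n$ is negligible, and rapidly decreasing, outside the range
\begin{equation}\label{freq}
x(\tau)\la X/Z',\qquad y(\tau)\la Y/Z',\qquad z(\tau)\la1 .
\end{equation}
With respect to $d^\times n$ we also have
\begin{equation}\label{norms}
\|\Phi\|_1\la Y/X^2,\qquad\|\Phi\|_2^2\la Y/(X^2Z').
\end{equation}

Except in \S\ref{sec:grh} we assume $0<\gamma<1/3$. We fix $0<\sigma\le(1-3\gamma)/100$, with also $\sigma\le(1-8\gamma)/100$ if $\gamma<1/8$. Let $R=X^\rho$, where $\rho>0$ is sufficiently small in terms of $\gamma$ and $\sigma$, and let $Z=Q^2R^{-61}$. Fix an even Schwartz function $\phi$ with $1_{[-1,1]}\le\hat\phi\le1_{[-2,2]}$, and write $\phi_Z(z)=Z^{-1}\phi(z/Z)$. We compare the sequences
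\[
a(n)=W(n)1_{z=0}\quad\text{and}\quad b(n)=W(n)\psi(z),\qquad\text{where }\psi(z)=\phi_Z(z)\sum_{c\le R}r_c(z).
\]
Major arc models of this kind are well known; see \cite{GMPP} for a recent use. We have $\psi\ll R^2/Z$ and $\sum_z|\psi(z)|\la R$. For a function $F$ on ideals put
\[
E(F)=\sum_{n\in\cO}F((n))\,(a(n)-b(n)).
\]
In the next three propositions $f,g\la1$ are arbitrary functions on ideals, and $g$ is supported on norms $\asymp M$. Each $s_i$ is a \emph{smooth factor}: $s_i(\mathfrak a)=U_i(N\mathfrak a/M_i)$, where $U_i$ is supported in a fixed compact subset of $(0,\infty)$ and has derivatives $\la1$.

\begin{prop}\label{pI}
If $M\ll X^{2-\gamma-\sigma}$, then $E(g*s_1)\ll XYR^{-1/200}$.
\end{prop}
\begin{prop}\label{pII}
If $X^{1+\gamma+\sigma}\ll M\ll X^{2-\gamma-\sigma}$, then $E(g*f)\ll XYR^{-1/200}$.
\end{prop}
\begin{prop}\label{pIII}
If $\gamma<1/8$ and $M\ll X^{1+\gamma+\sigma}$, then $E(g*s_1*s_2)\ll XYR^{-1/200}$.
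\end{prop}

Put $u(\mathfrak a)=9\log N\mathfrak a/\log P$. An ideal is \emph{rough} if $u(\mathfrak p)>1$ for all its prime factors. Define $\varrho$ by requiring that $\int\varrho(t)G(t)\,dt=\int W(n)\phi_Z(z)G(Nn)\,dn$ for all $G$. Then $\varrho$ is supported on $t\asymp P$, its integral is $\mathcal W$ up to a negligible error, and $\varrho^{(j)}\ll XYP^{-1-j}(\log X)^{O_j(1)}$.

\begin{prop}\label{pM}
Let $h$ be a fixed smooth function on $\mathbb R^k$, where $k\le9$. For rough $\mathfrak n$ let $F(\mathfrak n)=\sum_{\mathfrak p_1\cdots\mathfrak p_k=\mathfrak n}h(u(\mathfrak p_1),\dots,u(\mathfrak p_k))$, and let $F(\mathfrak n)=0$ otherwise. Then for any $A$,
\[
\sum_nF((n))b(n)=\sigma_0\sum_{\mathfrak n}F(\mathfrak n)\varrho(N\mathfrak n)+O(XY(\log X)^{-A}).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Heath-Brown's identity \cite{HBid} of order $10$ and dyadic partitions. On norms $\asymp P$, this writes $\Lambda_K$ as a sum of $\la1$ convolutions of at most $20$ factors. Their lengths are $\asymp P^{t_i}$ with $\sum t_i=1$, and each factor with $t_i>1/9$ is smooth. Let $\theta=(1+\gamma+\sigma)/3<2/5$. By \cite[Lemma 3.1]{Pol}, one of the following holds: some $t_i\ge1-\theta$; some subsum lies in $[\theta,1-\theta]$; or there are three $t_i\ge1-2\theta$ whose pairwise sums are at least $1-\theta$. Propositions \ref{pI}, \ref{pII} and \ref{pIII} cover these cases in turn. Hence $E(\Lambda_K)\la XYR^{-1/200}$.

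There are $\la X^{3/2}$ ideals whose norm is a proper prime power $\ll P$. So Proposition \ref{pM} with $h(u)=u$ and the Prime Ideal Theorem give
\begin{equation}\label{smooth}
\sum_n\Lambda_K((n))a(n)=\sigma_0\mathcal W+O(XY(\log X)^{-A}),
\end{equation}
and on the left we may keep only the $n$ for which $Nn=x^3+2y^3$ is prime. For these, $\Lambda_K=3\log x+O(\delta^3)$. Absorb a factor $\log X/\log x$ into $w_1$, and approximate the two intervals from above and below. This gives \eqref{asymp}.
\end{proof}

\section{Type I estimate}
\begin{lem}\label{slice}
Fix $z\in\Z$. For each ideal $\mathfrak m$, of content $d$ say, let $\omega_{\mathfrak m}(x,y)$ be supported on $x\asymp X$, $y\asymp Y$, with $\partial_x^i\partial_y^j\omega_{\mathfrak m}\la X^{-i}Y^{-j}$. For $M\le X^2$,
\[
\sum_{N\mathfrak m\le M}\Big|\sum_{\mathfrak m\mid x+y\vt+z\vt^2}\omega_{\mathfrak m}(x,y)-1_{d\mid z}\frac d{N\mathfrak m}\iint\omega_{\mathfrak m}\Big|\la M+X .
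\]
\end{lem}
\begin{proof}
We have $z(\mathfrak m)=d\Z$. So the inner sum is empty unless $d\mid z$, and then it runs over a coset of $\Gamma=\mathfrak m\cap\{z=0\}$, a lattice of covolume $\Delta=N\mathfrak m/d$. The dual of $\Gamma$ is $\Delta^{-1}\Gamma$ rotated through a right angle. By Poisson summation the error is
\[
\la\frac{XY}{\Delta}\#\{n\in\Gamma\setminus0:\ x(n)\la\Delta/Y,\ y(n)\la\Delta/X\}.
\]
Each such $n$ is a multiple of $d$ and has $\la1$ divisors $\mathfrak m$. For fixed $d$ and a dyadic range of $\Delta$ the total is therefore $\la\Delta+X/d\ll(M+X)/d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pI}]
Apply the lemma for each $z$, with total error $\la R(M+X)$. Only $z\la Z$ matters, and we may replace the integral by its value at $z=0$ at a cost $\la RYZ$. The Fourier series of $\psi$ takes values in $[0,1]$, and equals $1$ at rationals of denominator at most $R$. Hence $1-\sum_{d\mid z}\psi(z)$ lies in $[0,1]$ and vanishes for $d\le R$. What remains is $\la XY\sum_{d>R}d^{-2}$.
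\end{proof}

\begin{lem}\label{squares}
Let $\mathcal S$ be the set of $n$ divisible by some $\mathfrak q=\mathfrak p^j$ with $j\ge2$ and $N\mathfrak q\ge P^{1/9}$. Then
\[
\sum_{n\in\mathcal S}|W(n)\phi_Z(z)|+\sum_{n\in\mathcal S\text{ rough}}a(n)\ll X^{9/10}Y .
\]
\end{lem}
\begin{proof}
There are $\la l^{3/2}$ such $\mathfrak q$ of norm $\asymp l^3$, where $X^{1/9}\ll l\ll X$. The points of $\mathfrak q$ are $\gg l$ apart, so each $\mathfrak q$ contributes $\ll(X/lZ)(1+Y/l)(1+Z/l)$ to the first sum. This suffices, as $Z\ge X^{1/3}$. A rough imprimitive $n$ has content $\gg X^{1/9}$, and these contribute $\ll X^{8/9}Y$. Finally, a planar lattice of covolume $\Delta$ has $O(1+V/\Delta)$ primitive vectors in a symmetric convex set of area $V$. So each $\mathfrak q$ divides $O(1+XY/l^3)$ primitive $n$ in the support of $a$.
\end{proof}

\section{Sieve bounds}
Here we deduce Theorem \ref{thm2}. Following Ford and Maynard \cite{FM}, we use a sieve weight which has the right sign on ideals with no Type II factorization.

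\subsection{The sieve inequality}
If $\lambda_{\mathfrak d}\ll1$ is supported on $u(\mathfrak d)\le9/2$, then
\begin{equation}\label{harman}
E(\lambda*1_{\rm rough})\la XYR^{-1/200}.
\end{equation}
This is Harman's argument \cite[Theorem 3.1]{Har}. Terms with $u(\mathfrak d)>4$ fall under Proposition \ref{pII}. For the others, expand $1_{\rm rough}$ as a sum of $\mu_K(\mathfrak e)$ over divisors composed of primes with $u(\mathfrak p)\le1$. Terms with $u(\mathfrak{de})\le4$ fall under Proposition \ref{pI}. In the remaining terms, attach the primes of $\mathfrak e$ to $\mathfrak d$ in a fixed order until $u$ first exceeds $4$. It is then at most $5$. Perron's formula separates the one ordering condition linking the two parts of $\mathfrak e$, and Proposition \ref{pII} applies.

A squarefree rough $n$ in the support of $a$ gives a vector $\bu$ with entries $u_i=u(\mathfrak p_i)$, where $u_1\ge\dots\ge u_k>1$ and $9\le\sum u_i<10$. Write $u_S$ for the subsum over $S$. Call $\bu$ \emph{free} if no $u_S$ lies in $[4,5]$. In that case one of $u_S,u_{S^c}$ is below $4$ and the other is above $5$. Put
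\[
H_0(\bu)=\sum_{u_S<4}(-1)^{|S|},\qquad H(\bu)=H_0(\bu)-\sum_{i<j}\kappa(u_i,u_j),\qquad\kappa=1_{\mathcal R_1}+4\cdot1_{\mathcal R_2},
\]
where
\[
\mathcal R_1=\{\tfrac32<v\le u,\ \tfrac{10}3<u+v<4\},\qquad\mathcal R_2=\{u>\tfrac52,\ u+v<4,\ 2u+3v\ge9\}.
\]

\begin{lem}\label{sign}
Let $\bu$ be free and $k\ge2$. Then $H(\bu)\le0$. Moreover $H_0(\bu)<0$ only in these cases: $k=3$ and $u_1<4$, where $H_0=-2$; $k=5$, $u_1<4$ and $u_2+u_3+u_4<4$, where $H_0=-2$; and $k=7$, where $H_0\ge-20$.
\end{lem}
\begin{proof}
Pair $S$ with $S\cup\{k\}$. This shows that $H_0=\sum(-1)^{|S|}$ over ordered partitions $(S,S')$ of $\{1,\dots,k-1\}$ with $u_S,u_{S'}<4$. Each part has one, two or three elements. So $H_0=0$ if $k$ is even or $k=9$, we have $-20\le H_0\le0$ if $k=7$, and the case $k=3$ is clear.

Let $k=5$. If a part is $\{i\}$, then $u_i+u_5>5$. This forces $i=1$ and excludes all other partitions, so $H_0=-2$. Otherwise only partitions into pairs occur. If one does, then $u_1+u_4<4$. It follows that $u_1+u_3<4$, since otherwise $u_3>2$ and both $u_1+u_3$ and $u_2+u_4+u_5$ exceed $4$. If $u_1+u_2>5$, then $H_0=4$ and $(u_1,u_3)\in\mathcal R_2$. If $u_1+u_2<4$, then $H_0=6$, $u_3<2$ and $u_3+u_4+u_5>5$. Thus $u_4>3/2$ and $u_3+u_4>10/3$, and all six pairs from $u_1,\dots,u_4$ lie in $\mathcal R_1$.
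\end{proof}

Define $\tilde H$ by replacing $1_{u_S<4}$ and $\kappa$ by close smooth majorants, the first equal to $1$ on $[0,4]$ and the second symmetric. Let $\theta$ be smooth with $1_{[4,5]}\le\theta\le1_{[4-\sigma,5+\sigma]}$, and let $\Pi=\prod_S(1-\theta(u_S))$. By Lemma \ref{sign}, $1_{\rm prime}\ge\tilde H\Pi$ on squarefree rough $n$ in the support of $a$. We set $\tilde H=0$ on ideals that are not squarefree and rough.

Lemma \ref{squares} lets us ignore repeated prime factors, so \eqref{harman} bounds $E(\tilde H)$. Every term in the expansion of $\tilde H(\Pi-1)$ contains a factor $\theta(u_S)$. After separating the $u_i$ by a Fourier series, Proposition \ref{pII} bounds $E(\tilde H(\Pi-1))$. Now apply Proposition \ref{pM} and the Prime Ideal Theorem, and then let the smoothings shrink. We obtain
\begin{equation}\label{lower}
\sum_{(n)\text{ prime}}a(n)\ge\frac{\sigma_0\mathcal W}{\log P}\Big(1+\sum_{k\ge2}\int_{\bu\text{ free}}H(\bu)\frac{9\,du_1\cdots du_{k-1}}{u_1\cdots u_k}+o(1)\Big),
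\end{equation}
provided $\mathcal W\ge XY(\log X)^{-O(1)}$. The integrals are over $u_1\ge\dots\ge u_k>1$ with $\sum u_i=9$. The same argument with $1_{\rm rough}$ in place of $\tilde H\Pi$ gives the upper bound in Theorem \ref{thm2}.

\subsection{Numerical estimates}
We first bound the losses from $H_0<0$. For $k=3$, the identity $9/(u_1u_2u_3)=\sum_{i<j}1/(u_iu_j)$ shows that the loss is
\[
\int_1^4\log\Big(\frac4{5-u}\Big)\frac{du}u=\mathrm{Li}_2(\tfrac45)-\mathrm{Li}_2(\tfrac15)-\log\tfrac54\,\log4<0.555 .
\]
For $k=5$ the region has volume $\frac1{24}(\frac1{18}-\frac1{24})=\frac1{1728}$, and $u_1>11/3$ there. So the loss is below $0.003$. For $k=7$ the volume is at most $2^6/(6!\,7!)$ and $\prod u_i\ge3$, so the loss is below $0.002$.

The loss from $\kappa$ is $\iint\kappa(u,v)\sum_jJ_j\,du\,dv/(uv)$. Here $s=9-u-v>5$ and
\[
J_j=\frac9{j!}\int\frac{db_1\cdots db_{j-1}}{b_1\cdots b_j},
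\]
taken over $b_i>1$ with sum $s$ for which $(u,v,b_1,\dots,b_j)$ is free. Thus $J_1\le9/5$. Any nonempty subsum of the $b_i$ not exceeding $s/2$ lies in
\[
I=(5-u-v,\,4-u)\quad\text{or}\quad I'=(5-u,\,s/2].
\]

On $\mathcal R_1$, the interval $I'$ is empty, $I\subset(1,5/2)$ and $|I|<1$. Hence
\[
J_2=\frac9s\log\frac{4(4-u)}{(5-v)(5-u-v)}\le\frac95\log\frac{4v}{5-v}\le\frac95\log\frac83<1.77 .
\]
Since $u+2v<6$, no sum of two elements of $I$ lies in $I$. So for $j\ge3$ the two smallest $b_i$ have sum above $s/2$. This forces $j=3$ with all $b_i\in I$. That set has area at most $3/4$, and $b_1b_2b_3\ge15/4$ on it, so $J_3\le0.3$. By concavity,
\[
\iint_{\mathcal R_1}\frac{du\,dv}{uv}=\int_{10/3}^4\log\Big(\frac{2t}3-1\Big)\frac{dt}t\le\frac2{11}\log\frac{13}9<0.0669 .
\]
The loss is below $0.0669\times3.87<0.259$.

The triangle $\mathcal R_2$ has vertices $(\frac52,\frac32)$, $(\frac52,\frac43)$, $(3,1)$, and convexity gives $\iint_{\mathcal R_2}du\,dv/(uv)\le1/80$. Here $s\le31/6$, $I\subset(1,3/2)$ and
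\[
J_2\le\frac95\log\frac{4v(4-v)}{(5-v)(5-u)}\le\frac95\log\frac{4v(4-v)}{(5-v)(1+v)}\le\frac95\log\frac{12}7<0.971 .
\]
If $j=3$, the two smallest $b_i$ lie in $I$ because $u<3$, and the third exceeds $2$. Thus $J_3\le\frac94\log^2\frac32<0.371$. Ignoring freeness, $J_4\le\frac9{48}\cdot\frac{(7/6)^3}6<0.05$ and $J_5<0.001$. The loss is below $4\times3.2/80=0.16$.

The total loss in \eqref{lower} is less than $0.555+0.003+0.002+0.259+0.16=0.979$. Theorem \ref{thm2} follows.

\section{Lattices and the large sieve}
Let $\Lambda$ be a three dimensional lattice of covolume $1$, with dual $\Lambda^*$. Let $\PP_c$ be the set of cyclic subgroups $L$ of order $c$ in $\mathbb Q\Lambda^*/\Lambda^*$. This is the projective plane modulo $c$, so $c^2\le\#\PP_c\ll c^{2+\epsilon}$. For $L\in\PP_c$ and $w\in\Lambda$ put
\[
\Gamma_L=\{k\in\Lambda^*:k/c\in L\},\qquad r_L(w)=\sum_{\xi\text{ generates }L}e(\xi\cdot w).
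\]
The lattice $\Gamma_L$ has covolume $c^2$. Below, $\cC$ is a symmetric convex body and $\cC^\circ$ is its polar. All moduli, and the dimensions of all bodies and blocks, lie between $X^{-O(1)}$ and $X^{O(1)}$.

The first lemma plays the part of Siegel's mean value theorem.

\begin{lem}\label{siegel}
Let $\Lambda=\Lambda^*=\cO$, $v=\vol(\cC)/c^2$ and $\mathcal N=\#(\Gamma_L\cap t\cC\setminus0)$. For $j=1,2,3$, the mean of $\mathcal N^j$ over $L\in\PP_c$ and $t$ in a block is $\la v+v^j$.
\end{lem}
\begin{proof}
We may take the block at $1$. Let $0\ne\nu\in\cO$, and let $d$ be the greatest common divisor of $c$ and the content of $\nu$. Then $\nu\in\Gamma_L$ for a proportion at most $(d/c)^2$ of the $L$. Also $\nu\in t\cC$ for a set of $t$ of measure $\ll\vol(\cC)/|N\nu|$. Since $\sum_{|\nu|\le X^{O(1)}}d^2/|N\nu|\la1$, the case $j=1$ follows. Similarly $\nu/c\in\Gamma_L^*$ for a proportion at most $d/c$ of the $L$. So $\Gamma_L^*$ has on average $\la c^2\vol(\cC')$ nonzero points in $t^{-1}\cC'$, for any body $\cC'$.

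Let $\lambda_i$ be the successive minima of $(\Gamma_L,t\cC)$, and $\lambda_i^*$ those of the dual pair. We have shown that the events $\lambda_1\le s$ and $\lambda_1^*\le s$ have probabilities $\la s^3v$ and $\la s^3/v$. By the theorems of Minkowski and Mahler,
\[
\mathcal N\ll\lambda_1^{-1}+(\lambda_1\lambda_2)^{-1}+v\ll\lambda_1^{-1}+v/\lambda_1^*+v .
\]
So for $k$ exceeding a large multiple of $v$, the event $\mathcal N\ge k$ has probability $\la(v+v^2)k^{-3}$. This gives the other two cases.
\end{proof}

\begin{lem}\label{ls}
Let $f$ be supported on $\Lambda\cap\cC\setminus0$. Let $\ell=1$, or let $\ell$ exceed a fixed positive power of $X$. Put $n_L=\#(\Gamma_L\cap C^2\ell^{-1}\cC^\circ)$. Then
\[
\sum_{C\le c<2C}\sum_{L\in\PP_c}\frac1{n_L}\Big|\sum_wf(w)r_L(w)\Big|^2\la C\ell^2\vol(\cC)\|f\|_2^2 .
\]
\end{lem}
\begin{proof}
Let $\ell=1$. Choose $\Omega\ge1_{2\cC}$ with $\hat\Omega\ll\vol(\cC)$ supported in $\frac14\cC^\circ$. By Poisson summation, $\sum_{L'}|\sum_w\Omega r_L\bar r_{L'}|$ is $\ll\vol(\cC)$ times the number of pairs $(\xi,\xi')$ in which $\xi$ generates $L$, $\xi'$ has order $c'\in[C,2C)$, and $\xi-\xi'\in\frac14\cC^\circ$. The vector $k=cc'(\xi-\xi')$ lies in $\Gamma_L\cap C^2\cC^\circ$. Given $k$ and $\xi$, the congruence $c'\xi\equiv k/c$ fixes $c'$ modulo $c$. So there are $\ll Cn_L$ pairs. Selberg's form of Bessel's inequality now gives the result, even for $f$ supported on $2\cC$.

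For large $\ell$ we lengthen the sum by auxiliary primes; compare \cite{HBq}. Split the primes in $[\ell,2\ell]$ into $O(1)$ sets of nearly equal size, so many that each $c$ is coprime to all members of some set. Fix a set, and consider the $c$ coprime to its members $p$. Then $r_L(pw)=r_L(w)$. Apply the first part to $f'(w')=\sum_{pw=w'}f(w)$ and the body $\ell\cC$. Each inner sum is multiplied by $\gg\ell/\log\ell$, while $\|f'\|_2^2\ll\ell\|f\|_2^2$.
\end{proof}

\section{Proof of Proposition \ref{pII}}
We shall reduce to the following statement, in which no narrow region appears.

\begin{prop}\label{pinc}
Let $\Lambda\subset\mathbb R^3$ have covolume $1$ and no nonzero vector shorter than $R^{-2}$. Suppose that $A\gg R^{20}B$, $B^2\ge R^{100}A$ and $AB=RZ$. Let $f,g\la1$ be supported on vectors $\bb\in\Lambda$ and $\ba\in\Lambda^*$ of content at most $R^2$, with $|\bb|\asymp B$ and $|\ba|\asymp A$. Then
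\[
\sum_{\ba,\bb}g(\ba)f(\bb)\big(1_{\ba\cdot\bb=0}-\psi(\ba\cdot\bb)\big)\la A^2B^2R^{-1/160}.
\]
\end{prop}

\subsection{Straightening the narrow region}
Write $n=\alpha\beta$, where $\beta$ is a balanced generator of the shorter factor. Thus $\beta$ lies in a block at $B_1$, with $X^{1+\gamma+\sigma}\ll B_1^3\ll X^{3/2}$. Put $A_1=X/B_1$. The $n$ of content above $R^2$ contribute $\la RXY\sum_{d>R^2}d^{-2}$. So we may assume that $\alpha$ and $\beta$ have content at most $R^2$.

Let $\delta_1=\delta R^{-60}$ and $\mathcal U=1+\frac1{10}\cP(\delta_1,\delta\delta_1)$, a set of measure $|\mathcal U|\asymp\delta\delta_1^2$. Insert the identity
\[
1=|\mathcal U|^{-1}\int1_{\mathcal U}(\beta/B_1t)\,d^\times t,
\]
in which $t$ runs over a block at $1$. We may assume $|z(n)|\le RZ=\delta\delta_1X$. Then $\alpha t/A_1$ lies in a bounded dilate of $\cP(\delta,\delta\delta_1)$. With $s_1=(\delta^2\delta_1)^{1/3}$ and $s_2=(\delta\delta_1^2)^{1/3}$, put
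\[
\ba=s_1\Big(\frac z{\delta\delta_1},\frac y\delta,x\Big)(\alpha t),\qquad\bb=s_2\Big(x,\frac y{\delta_1},\frac z{\delta\delta_1}\Big)(\beta/t).
\]
Then $\ba\cdot\bb=z(\alpha\beta)$. The vector $\bb$ lies in a lattice $\Lambda_t$ of covolume $1$, and $\ba$ lies in its dual. Their lengths are $\asymp B=s_2B_1$ and $\asymp A=s_1A_1$, where
\[
AB=RZ,\qquad A/B\gg R^{20},\qquad B^2/A=\delta_1B_1^3/X\ge R^{100}.
\]
The weight $W(\alpha\beta)$ is a function of $(\ba/A,\bb/B)$ with derivatives $\la1$, so a Fourier series separates the variables. Since $A^2B^2/|\mathcal U|\asymp XY$, Proposition \ref{pinc} deals with all $t$ for which $\Lambda_t$ has no nonzero vector shorter than $R^{-2}$.

The other $t$ have measure $\la R^{-6}$, by Lemma \ref{siegel}. Let $\omega(\beta)\le1$ be their share of the inserted integral. H\"older's inequality and Lemma \ref{siegel} with $j=3$ give $\sum\omega(\beta)\la B_1^3R^{-4}$. By Lemma \ref{slice} they contribute $\la R\,(R^2XYR^{-4}+B_1^3)\ll XY/R$. It remains to prove Proposition \ref{pinc}.

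\subsection{Removing the model}
The successive minima of $\Lambda$ and $\Lambda^*$ lie between $R^{-4}$ and $R^4$, up to constants. The lattice $\Lambda$ has $O(R^6r^3)$ nonzero vectors of length at most $r$. The cross product of two vectors of either lattice lies in the other. For primitive $\bb$, the lattice $\Lambda^*\cap\bb^\perp$ has covolume $|\bb|$, so it has $O(1+A^2/|\bb|)$ primitive vectors of length $\ll A$. The same holds with the roles exchanged.

Fix the contents $d_1,d_2$ of $\ba,\bb$, and put $m=d_1d_2$. Then
\[
\psi(mz)=\phi_{Z/m}(z)\sum_{c\le R}\lambda_cr_c(z),\qquad\lambda_c=\frac1m\#\{\xi\in\mathbb Q/\Z:m\xi=1/c,\ \ord\xi\le R\}.
\]
Here $0\le\lambda_c\le1$, and $\lambda_c=1$ for $c\le R/m$. Replace $A,B,Z,\psi(z)$ by $A/d_1,B/d_2,Z/m,\psi(mz)$. Now $f$ and $g$ are supported on primitive vectors, $AB=RZ$, $A\gg R^{18}B$ and $B^2\ge R^{96}A$. It suffices to prove the bound $\la A^2B^2S^{-1/160}$ with $S=\max(1,R/m)$, since this can be summed over $d_1,d_2$.

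Write $\hat f(\xi)=\sum f(\bb)e(\xi\cdot\bb)$ and $Tf(\ba)=\sum_{\bb\perp\ba}f(\bb)=\int_0^1\hat f(t\ba)\,dt$. For $s\asymp A$ define $f_s$ by
\[
\hat f_s(\xi)=\hat f(\xi)\sum_{\omega\in\mathbb Q\Lambda^*}\lambda_{\ord\omega}\,\hat\phi(Z|\xi-\omega|/s),
\]
where orders are taken modulo $\Lambda^*$. The terms are supported on disjoint balls of radius $\asymp R/B$. When $s=|\ba|$ and $\xi=t\ba$, the terms with $\omega\in\mathbb Q\ba$ add up to the Fourier series of $\psi$ at $t$. Hence
\begin{equation}\label{match}
\sum_\bb f(\bb)\psi(\ba\cdot\bb)=Tf_{|\ba|}(\ba),
\end{equation}
unless some other ball meets the line $\mathbb R\ba$. In that case $\ba$ is orthogonal to the nonzero vector $\ba\times(\ord\omega)\omega$, of length $\ll AR^2/B$. There are $\ll R^6A^2(AR^2/B)^2\le A^3R^{-86}$ such $\ba$. Each contributes $O(R^3B^2/A)$, so they may be discarded.

By \eqref{match} and the fundamental theorem of calculus in $s$, it is enough to show
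\begin{equation}\label{goalT}
\sum_{\ba\text{ primitive},\,|\ba|\asymp A}|TF(\ba)|\la A^2B^2S^{-1/160}\qquad\text{for }F=f-f_s\text{ and }F=s\partial_sf_s .
\end{equation}
In both cases $F\la R^4$, and $F$ is negligible unless $|\bb|\asymp B$. Moreover
\begin{equation}\label{vanish}
\hat F(\omega+\zeta)=0\qquad(\ord\omega\le R/m,\ |\zeta|\le R^{1/2}/B).
\end{equation}
We also claim that
\begin{equation}\label{mult}
\sum_\bb|F(l\bb)|^2\la(B/l)^3\qquad(l\le R^{20}).
\end{equation}
Write $\lambda_c=\sum_{c\mid q}\lambda_q'$. Then $f_s$ is the convolution of $f$ with a smooth function times $\sum_q\lambda'_qq^31_{q\Lambda}$. As $f$ lives on primitive vectors, only $q$ coprime to $l$ affect $f_s$ on $l\Lambda$. On $l\Lambda$ we may therefore replace $\lambda_c$ by $1_{(c,l)=1}\sum_{d\mid l}\mu(d)\lambda_{cd}\la1$. The remaining balls are disjoint modulo $l^{-1}\Lambda^*$, and Parseval's identity gives \eqref{mult}. The same argument applies to $s\partial_sf_s$.

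Using $F\la R^4$ for $l>R^{20}$, we deduce
\begin{equation}\label{tail}
\sum_{l\ge U}l\sum_\bb|F(l\bb)|\la B^3/U\qquad(1\le U\le R).
\end{equation}
So vectors $\bb$ of content at least $S^{1/4}$ contribute $\la A^2B^2S^{-1/4}$ to \eqref{goalT}. This settles the case $S=1$. Otherwise fix $l<S^{1/4}$, put $B'=B/l$, and let $G(\bb)=F(l\bb)1_{\bb\text{ primitive}}$. Then $\|G\|_2^2\la B'^3$, and
\begin{equation}\label{SW}
\hat G(\omega+\zeta)\la B'^3S^{-3/4}\qquad(\ord\omega\le S^{1/4},\ |\zeta|\le S^{1/4}/B').
\end{equation}
To see this, detect primitivity by $\sum_{d\mid\bb}\mu(d)$. Terms with $d\le S^{1/2}$ vanish by \eqref{vanish}, and \eqref{tail} bounds the rest. By the Cauchy--Schwarz inequality it now suffices to prove that
\begin{equation}\label{goalG}
\sum_{\ba\text{ primitive},\,|\ba|\asymp A}|TG(\ba)|^2\la AB'^4S^{-1/80}.
\end{equation}

\subsection{Switching to congruences}
This step follows \cite{HB}. Let $\Omega\ge0$ be a smooth majorant for the range of $|\ba|/A$, compactly supported away from $0$. For any nonzero $\ba\in\Lambda^*$, the condition $\bb_1\times\bb_2\in\Z\ba$ is an equivalence relation on primitive vectors orthogonal to $\ba$. It always holds if $\ba$ is primitive. By positivity, the left side of \eqref{goalG} is at most
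\[
\sum_{D\in\Z}\sum_\ba\Omega(|\ba|/A)\sum_{\substack{\bb_1,\bb_2\perp\ba\\ \bb_1\times\bb_2=D\ba}}G(\bb_1)\overline{G(\bb_2)} .
\]
Here $D\ll D_*=B'^2/A$. Put $H=S^{1/80}$. Given $\bb_1$ and $D$, there are $O(A^2/B')$ choices of $\ba$, and then $O(1)$ choices of $\bb_2$. So the terms with $|D|\le D_*/H$ contribute $\la AB'^4/H$.

For larger $|D|$ the condition is $\bb_1\times\bb_2\in D\Lambda^*$. This means that $\bb_1\equiv j\bb_2\pmod D$ for a unit $j$. The weight $\Omega(|\bb_1\times\bb_2|/A|D|)$ has derivatives of order $i$ that are $\ll(H/B')^i$. We separate it by Fourier inversion, and then apply the Cauchy--Schwarz inequality to the congruence form. This twists $G$ by $e(\zeta\cdot\bb)$, with $\zeta$ integrated against $H^3B'^3(1+B'|\zeta|/H)^{-100}$, a weight of mass $O(H^6)$. By orthogonality the twisted form equals
\[
\frac1{|D|^3}\sum_{c\mid D}\frac{\varphi(|D|)}{\varphi(c)}\sum_{L\in\PP_c}|G_L(\zeta)|^2,\qquad G_L(\zeta)=\sum_\bb G(\bb)e(\zeta\cdot\bb)r_L(\bb).
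\]
Its sum over $D$ is $\la(H/D_*)\sum_{c\ll D_*}c^{-2}\sum_L|G_L(\zeta)|^2$.

Cross products of vectors of $\Gamma_L$ lie in $c\Lambda$. So the minima of $\Gamma_L$ satisfy $\lambda_1\gg R^{-4}$, $\lambda_1\lambda_2\ge cR^{-2}$ and $\lambda_1\lambda_2\lambda_3\gg c^2$. Hence $\Gamma_L$ has $O(1+R^4r)$ points of length at most $r$ when $r\ll c$. Lemma \ref{ls} with $\ell=1$ now gives, for $C\ll D_*$,
\[
\sum_{C\le c<2C}c^{-2}\sum_L|G_L(\zeta)|^2\la B'^6\Big(\frac1C+\frac{R^4C}{B'}\Big)\ll B'^6\Big(\frac1C+\frac1R\Big).
\]
We use this if $c>S^{1/10}$ or $|\zeta|>S^{1/4}/B'$, and use \eqref{SW} otherwise. The total is $\la H^7S^{-1/10}B'^6/D_*=AB'^4/H$. This proves \eqref{goalG}, and with it Propositions \ref{pinc} and \ref{pII}. \qed

\section{Proof of Proposition \ref{pIII}}
We may assume $MM_1M_2\asymp X^3$. A smooth partition of unity modulo units turns the sum into
\[
\sum_{m,\alpha,\beta\in\cO}g(m)U_1(\alpha/A_1)U_2(\beta/A_2)\,(a-b)(m\alpha\beta).
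\]
Here $A_i^3=M_i$, the $U_i$ are now smooth functions of compact support on $K_\infty^*$, and $m$ lies in a block at $M^{1/3}$.

The plan is as follows. Poisson summation replaces $\alpha\beta$ by a variable of norm at most about $V=M\delta^{-6}$. The ordinary large sieve would then give about $XY$, with no saving. But $V$ is smaller than $XY$ when $\gamma<1/8$, and Lemma \ref{ls} saves a factor $(XY/V)^{1/6}$.

\subsection{The delta method and Poisson summation}
We use the delta method of Duke, Friedlander and Iwaniec \cite{DFI}, in the form given in \cite[Theorem 1 and Lemmas 5 and 9]{HBd}. It states that
\[
1_{z=0}=\sum_cr_c(z)\Delta_c(z),\qquad\Delta_c(z)=c_QQ^{-2}h(c/Q,z/Q^2),\qquad c_Q=1+O(Q^{-A}).
\]
The function $h(r,t)$ vanishes for $r>\max(1,2|t|)$. For $r\ll1$ it satisfies
\[
\partial_t^kh\ll r^{-1-k}\big(r^A+\min(1,r/|t|)^A\big),\qquad\int w_3(t)h(r,t)\,dt=1+O(r^A).
\]
Thus $W\Delta_c$ is a weight of width $cQ$, and
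\[
a-b=\sum_{c\le2Q}r_c(z)\Phi_c,\qquad\Phi_c=W\cdot(\Delta_c-1_{c\le R}\phi_Z).
\]
As $Z\ge RQ$, the function $\Phi_c$ satisfies \eqref{freq} and \eqref{norms} with $Z'=cQ$.

Fix a balanced generator for each ideal, and write $m/c=m'/\kappa$ in lowest terms, with $\kappa$ such a generator. Let $F(\alpha,\beta)=U_1(\alpha/A_1)U_2(\beta/A_2)\Phi_c(m\alpha\beta)$, and $\hat F(\xi_1,\xi_2)=\iint F\,\ee(-\xi_1\alpha-\xi_2\beta)$. For $(j,c)=1$, Poisson summation modulo $\kappa$ gives
\begin{equation}\label{poisson}
\sum_{\alpha,\beta}F(\alpha,\beta)\,\ee\Big(\frac{jm\alpha\beta}c\Big)=\frac1{|N\kappa|}\sum_{u,v\in\cO}\ee\Big(-\frac{\overline{jm'}\,uv}\kappa\Big)\hat F\Big(\frac u\kappa,\frac v\kappa\Big),
\end{equation}
where the bar denotes inversion modulo $\kappa$.

The terms with $u=0$ add up to $\sum_{\beta:\,c\mid m\beta}\int F\,d\alpha$. The integral is $\la XY/(MM_2)$. For $c\le R$ we gain a further factor $Z/X$, because $\int\Phi_c\,dz$ is negligible and $\Phi_c$ is concentrated on $z\la Z$. There are $\la MM_2/c^3$ pairs with $c\mid m\beta$. Summing over $j$ and $c$, these terms contribute $\la XY/R$. The same holds for $v=0$. It also holds for $u=v=0$, since $\sum_m|N\kappa|^{-1}\la M/c^3$.

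Now let $uv\ne0$ and $C\le c<2C$. Put
\[
H=X/(CQ),\qquad\lambda=Q/C\gg1 .
\]
Integration by parts lets us assume $|u|\la CH/A_1$ and $|v|\la CH/A_2$. Split $u$ and $v$ into $\la1$ blocks, at $u_0$ and $v_0$ say. Then
\[
V'=|N(u_0v_0)|\la(CH)^6M/X^3=V .
\]
Substitute $\alpha\kappa/u$ and $\beta\kappa/v$ for the variables in $\hat F$, and separate $u,v$ from $U_1,U_2$ by Mellin inversion. At a cost $\la1$, and up to a character of $u$ times a character of $v$, this replaces $\hat F(u/\kappa,v/\kappa)$ by $|N(\kappa^2/uv)|\,\cK_0(uv/\kappa^2m)$, where
\[
\cK_0(s)=\iint U_3(\alpha/T_1)U_4(\beta/T_2)\Phi_c(\alpha\beta/s)\,\ee(-\alpha-\beta)\,d\alpha\,d\beta .
\]
Here $T_1=A_1u_0/\kappa$, $T_2=A_2v_0/\kappa$, and $U_3,U_4$ are of the same type as $U_1,U_2$.

\subsection{The kernel}
Normalize by setting $\cK=(X^2/Y)|N(T_1T_2)|^{-1/2}\cK_0$.

\begin{lem}\label{kernel}
The Mellin transform of $\cK$ is negligible outside \eqref{freq}, with $Z'=CQ$. Convolution with $\cK$ on $K_\infty^*$ has norm $\la1$ on $L^2$, and norm $\la(\lambda V/V')^{1/6}$ on $L^3$.
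\end{lem}
\begin{proof}
We have $\int\cK_0\chi\,d^\times s=\tilde\Phi_c(\chi)I_1I_2$, where $I_1=\int U_3(\alpha/T_1)\chi(\alpha)\ee(-\alpha)\,d\alpha$ and $I_2$ is similar. Expand $U_3$ in characters and apply the local functional equation, whose gamma factors have modulus one on the critical line. This gives $I_i\la|NT_i|^{1/2}$. The first two claims follow from \eqref{freq} and \eqref{norms}, as does the bound $\|\cK\|_2^2\la\lambda\delta^{-3}$.

Next we locate $\cK$. The $K_\infty$-valued operator $\mathcal D=(D_2+\vt D_1+\vt^2D_0)/2\pi i$ satisfies $\mathcal D\ee(\alpha)=\alpha\ee(\alpha)$. With $n=\alpha\beta/s$ we therefore have
\[
s\,\ee(-\alpha-\beta)=n^{-1}\mathcal D_\alpha\mathcal D_\beta\,\ee(-\alpha-\beta).
\]
On our weights the three coordinates of $\mathcal D$ cost at most $H,\delta H,\delta^2H$. Multiplication by the coordinates of $n^{-1}$ costs $1/X,\delta/X,\delta^2/X$. Recall that $\cP(\delta,\delta^2)$ is closed under products. Integrating by parts, we see that multiplying $\cK_0$ by $x(s)$, $y(s)/\delta$ or $z(s)/\delta^2$ gives $H^2/X$ times a sum of integrals of the same type. By iteration, $\cK$ is negligible outside $X^\epsilon(H^2/X)\cP(\delta,\delta^2)$.

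On the support of $\cK$ we have $|Ns|\gg V'/(C^6M)$. So $\cK$ lives on a set of $d^\times s$-measure $\la\delta^3V/V'$. Hence $\|\cK\|_1\la(\lambda V/V')^{1/2}$, which bounds the norm on $L^\infty$. Interpolation with $L^2$ completes the proof.
\end{proof}

\subsection{Application of the large sieve}
Let $d$ be the greatest common divisor of $c$ and the content of $m$. We first treat $d=1$. Then $m/c$ generates some $L\in\PP_c$, and $m\in\Gamma_L$. The group $L$ determines $c$ and $\kappa$, and hence the kernel $\cK=\cK_L$. As $j$ varies, $-\overline{jm'}/\kappa$ runs over the generators of a group $L^*\in\PP_c$. The map $L\mapsto L^*$ is an involution. We must bound
\[
\Sigma=\frac Y{X^2}\Big(\frac{X^3}{MV'}\Big)^{1/2}\sum_L\sum_{m:\,\langle m/c\rangle=L}g(m)\sum_wf(w)r_{L^*}(w)\,\cK_L\Big(\frac w{\kappa^2m}\Big),
\]
where $f\la1$ is supported on a block at $u_0v_0$ and does not depend on $L$.

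Let $\cP_1=2\cP(1/\delta H,1/H)$, which has volume $\asymp\varpi=1/(\delta H^2)$. In logarithmic coordinates, take a product of three dilates of $\phi$ at scales $X^{-\epsilon}(1,1/\delta H,1/H)$, and truncate it. This gives a function $k\la1/\varpi$ such that $k(s)\ne0$ only if $s^{\pm1}\in\cP_1$. By Lemma \ref{kernel}, $\cK_L=k*\cK_L*k$ up to a negligible error. The sum over $L,m,w$ thus equals $\sum_L\int B_L(t)F_{L^*}(t)\,d^\times t$, where $t$ runs over a block at $u_0v_0$ and
\begin{gather*}
F_L(t)=\sum_wf(w)r_L(w)k(w/t),\qquad G_L(t)=\sum_{m:\,\langle m/c\rangle=L}g(m)k(t/m),\\
B_L(t)=(\cK_L*G_L)(t/\kappa^2).
\end{gather*}

Define $\ell$ by $\ell^3V'=XY$. Since $XY/V\gg X^{1-8\gamma-\sigma}$, this is admissible in Lemma \ref{ls}. Apply that lemma with $\cC=t\cP_1$, write $n_L(t)$ for the weights, and integrate. We get
\begin{equation}\label{Fbd}
\sum_L\int\frac{|F_L(t)|^2}{n_L(t)}\,d^\times t\la C\ell^2V'^2 .
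\end{equation}
Lemma \ref{siegel} applies to $n_L(t)-1$ with $v\asymp C^4/(\ell^3V'\varpi)=\lambda^{-2}$. It gives
\[
\sum_L\|n_L-1\|_3^3\la C^3\lambda^{-2}.
\]
It also applies to $|G_L(t)|\la\varpi^{-1}\#(\Gamma_L\cap t\cP_1\setminus0)$, with $v\asymp v_1=M\varpi/C^2=M\delta/X\ll X^\sigma$. It gives $\sum_L\|G_L\|_j^j\la C^3\varpi^{-j}(v_1+v_1^j)$ for $j=2,3$. Now write $n_{L^*}=1+(n_{L^*}-1)$, and use H\"older's inequality and Lemma \ref{kernel}:
\begin{equation}\label{Bbd}
\sum_L\int|B_L|^2n_{L^*}\,d^\times t\la\frac{C^3v_1^{2/3}X^{2\sigma}}{\varpi^2}\Big(1+\Big(\frac{\lambda V}{V'}\Big)^{1/3}\lambda^{-2/3}\Big)\la\frac{C^3v_1^{2/3}X^{2\sigma}}{\varpi^2}\Big(\frac V{V'}\Big)^{1/3}.
\end{equation}
Note that $C^2/\varpi=X^2/Y$. By \eqref{Fbd}, \eqref{Bbd} and the Cauchy--Schwarz inequality,
\[
|\Sigma|^2\la\frac{X^{3+2\sigma}}Mv_1^{2/3}(XY)^{2/3}V^{1/3}=(XY)^2X^{2\sigma-(1-8\gamma)/3}.
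\]

For general $d$, the group $L$ has order $c/d$, we have $m/d\in\Gamma_L$, and each generator of $L^*$ occurs $\varphi(c)/\varphi(c/d)\le d$ times. The argument is otherwise the same. The bound \eqref{Fbd} is divided by $d$. In \eqref{Bbd}, $C^3$ and $v_1$ become $(C/d)^3$ and $v_1/d$. So the bound for $|\Sigma|$ is multiplied by $d^{-4/3}$, and we may sum over $d$. This proves Proposition \ref{pIII}. \qed

\section{Proof of Proposition \ref{pM}}
\subsection{Expansion in Gr\"ossencharacters}\label{sec:exp}
For $n$ coprime to $c$, expand $r_c(z(n))=\sum\kappa_c(\chi_0)\chi_0(n)$ in characters of $(\cO/c)^*$. The coefficient vanishes unless $\chi_0$ is trivial on $(\Z/c)^*$. In that case it is $\varphi(c)/\varphi_K(c)$ times a Gauss sum of modulus at most $N(\mathfrak f)^{1/2}$, where $\mathfrak f$ is the conductor. Collect the terms with $c\le R$ according to the primitive character. The total coefficient is $\kappa(\chi_0)\ll N(\mathfrak f)^{-1/7}$.

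For the trivial character $\kappa_c(1)=\varphi(c)\mu_K(c)/\varphi_K(c)$. Counting the units modulo $p$ with $z\equiv0$ gives $1+\kappa_p(1)=p(p-1)(p+1-\nu_p)/\varphi_K(p)$. If $\gamma_0$ is the residue of $\zeta_K$ at $1$, it follows that
\begin{equation}\label{series}
\sum_{c\ge1}\kappa_c(1)=\gamma_0\sigma_0 .
\end{equation}

Let $\Phi=W\phi_Z$ and $b'=\Phi\sum\kappa(\chi_0)\chi_0$, the sum being over primitive characters. Then $b'=b$ on rough $n$, and $|b'|\le R^{O(1)}|\Phi|$. Poisson summation over the units gives
\[
\sum_{\varepsilon\in\cO^*}b'(\varepsilon n)=\int\kappa(\chi_0)\tilde\Phi(\chi_\infty)\chi((n))\,d\chi .
\]
Here $\chi=\chi_0\chi_\infty$ runs over primitive unitary Hecke characters. These form lines $\{\chi N^{it}\}$, on which $d\chi$ is a constant multiple of $dt$. For each $\chi_0$ the frequencies lie on lines parallel to $\vt^2$, through a translate of a fixed planar lattice. The line $\{N^{it}\}$ contributes $\kappa(1)\varrho(|Nn|)/\gamma_0$. By \eqref{series} it gives the main term of the proposition.

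Put $H=\delta^{-2}R^{130}$ and $\mathcal X=\{x\ll H,\ y\ll H^{1/2},\ z\ll R\}$. By \eqref{freq}, the remaining characters may be restricted to the family $\mathcal F$ of those $\chi\ne N^{it}$ with $N\mathfrak f\le R^3$ and frequency in $\mathcal X$.

\subsection{Mean values}
Write $F\preceq G$ for $F\ll R^{O(1)}G$, with an absolute exponent. Note that $H^{3/2}\preceq P^\gamma$. Call a subset of $\mathcal F$ \emph{spaced} if it has $O(1)$ points in each unit interval of each line.

\begin{lem}\label{moments}
For $f\la1$ and $M\le X^{O(1)}$ we have
\begin{equation}\label{mvt}
\int_{\mathcal F}\Big|\sum_{N\mathfrak m\asymp M}f(\mathfrak m)\chi(\mathfrak m)\Big|^2d\chi\preceq(H^{3/2}+M)M,
\end{equation}
and the same bound holds for a sum over a spaced set. Moreover
\[
\int_{\mathcal F}|L(\tfrac12,\chi)|^2d\chi\preceq H^{3/2},\qquad\int_{\mathcal F}|L(\tfrac12,\chi)|^4d\chi\preceq H^{9/4}.
\]
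\end{lem}
\begin{proof}
Fix $\chi_0$ and put $B=M^{1/3}$. Pass to generators $m$, and use a smooth partition of unity to confine $m/B$ to a small ball, on which we fix a logarithm. Up to a factor of modulus one, the sum becomes $S(\tau)=\sum f_1(m)\ee(\tau\log(m/B))$ with $f_1\la1$. This is defined for all $\tau\in K_\infty$ and has bounded spectrum. So its values are bounded by its local averages, and it suffices to estimate integrals over $\tau\in\mathcal X$.

Gallagher's lemma bounds $\int_{\mathcal X}|S|^2$ by $R^{O(1)}H^3$ times the mean square, over $t$, of the number of $m$ in $2Bt\,\cP(H^{-1/2},H^{-1})$. So \eqref{mvt} follows from Lemma \ref{siegel}.

The analytic conductor is $\preceq(1+|\tau|)^3$. The approximate functional equation \cite[Theorem 5.3]{IK} and Mellin inversion reduce $L(\frac12,\chi)$ to sums $B^{-3/2}S(\tau)$ with $B^3\la R^{3/2}(1+|\tau|)^{3/2}$. After expanding $\chi_0$ in additive characters, we may take $f_1(m)=U(m/B)\ee(\xi m)$ with $U$ smooth. The mean value estimate now gives the second moment. Applied to $S^2$, it also gives the fourth moment for $|x(\tau)|\le H^{3/4}$. By symmetry it remains to prove that
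\begin{equation}\label{four}
\int_{\tau\in\mathcal X,\ T\le x(\tau)\le2T}|S(\tau)|^4d\tau\preceq B^6H^{9/4}\qquad(H^{3/4}\le T\ll H,\ B\le RH^{1/2}).
\end{equation}
We adapt the idea of Heath-Brown's twelfth moment estimate \cite{HB12}.

\emph{Reduction to short mean squares.} Let $G=H^{1/4}$, $T_1=H^{5/8}$ and $\mathcal T=\{x\asymp T,\ |y|,|z|\le T_1\}$. Choose a smooth $\Omega$ of compact support, with $\hat\Omega\ge0$ and $\hat\Omega\ge1$ on the unit ball. Then
\[
J(\tau):=\int|S(\tau+v)|^2\hat\Omega(v/G)\,dv=G^3\sum_{h}\ee(\xi h)\sum_mU_h(m/B)\,\ee(\tau\log(1+h/m)),
\]
where $|h|\ll B/G$ and the $U_h$ have bounded derivatives. The term $h=0$ gives $O(G^3B^3)$. For $h\ne0$ apply Poisson summation in $m$, with dual variable $k$.

Use subscripts $j=1,2,3$ for the embeddings, and put $F_j=T|h_j|/B\ll T/G$. As $F_1F_2F_3\ge(T/B)^3$, the term $k=0$ is negligible. Only $|k_j|\la(1+F_j)/B$ matter, so there are $\la B^{-3}\prod(1+F_j)$ other terms. Each is $\la B^3\prod(1+F_j)^{-1/2}$ by the second derivative test. If $|Nh|\le B^3/T$, then $\prod(1+F_j)\ll T^2$, so these $h$ contribute $\la G^3B^3$ in all. Thus $J\la G^3(B^3+|\mathcal E|)$, where $\mathcal E$ is the sum over $|Nh|>B^3/T$. We shall prove that
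\begin{equation}\label{Ebd}
\int_{\mathcal T}|\mathcal E|^2\la TT_1^2B^6G^{-3}.
\end{equation}
This implies \eqref{four}. Indeed, on a cube of side $G/10$ both $\max|S|^2$ and $\int|S|^2$ are $\la\min J$. Summing over cubes, the integral in \eqref{four} is
\[
\la G^3B^3\int_{\mathcal X}|S|^2+G^3\int_{\mathcal T}|\mathcal E|^2\preceq B^6(G^3H^{3/2}+TT_1^2)\ll B^6H^{9/4}.
\]

\emph{Stationary phase.} In $\mathcal E$ we have $F_1F_2F_3>T^2$, so every $F_j\gg G^2$. Put $n=-hk$. Only $|n_j|\asymp F_j^2/T\ll N_0:=T/G^2$ matter. At each place the phase $\tau\log(1+h/m)-km$ has one nondegenerate stationary point, at $m+h/2=h\sqrt{\tau/n+1/4}$. Hence
\[
\mathcal E(\tau)=B^3\sum_{h,k}\frac{w_{h,k}(\tau/T)}{|N(Tn)|^{1/4}}\,\ee\big(\tau q(\sqrt{n/\tau})\big),\qquad q(s)=2\sinh^{-1}\frac s2+s\sqrt{1+\frac{s^2}4}.
\]
The $w_{h,k}$ have bounded derivatives, the branch of $\sqrt n$ is determined by $h,k$, and $q(s)=2s+O(s^3)$. Each $n$ arises $\la1$ times. Restrict $n$ to one of $\la1$ blocks, with $|Nn|\asymp\nu$.

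Expand the square against a smooth majorant of $\mathcal T$. For a pair $n,n'$ put $\omega=\sqrt n-\sqrt{n'}$. The phase is $z(2\omega\sqrt\tau\,(1+\epsilon(\tau)))$, where $\epsilon$ and its invariant derivatives are $O(G^{-2})=O(T_1/T)$. Use the coordinates $(x/T,y/T_1,z/T_1)$ of $\tau$. Up to factors $\asymp1$, the three partial derivatives of the phase are
\[
T^{1/2}z(\omega)+O(\Delta),\qquad T_1T^{-1/2}y(\omega)+o(\Delta),\qquad T_1T^{-1/2}x(\omega)+o(\Delta),
\]
where $\Delta=T_1T^{-1/2}|\omega|$. So one of them is $\gg T^{1/2}|z(\omega)|+\Delta$ throughout, and all higher derivatives are at most of this order. The pair is therefore negligible unless
\begin{equation}\label{close}
|\omega|\la T^{1/2}/T_1,\qquad z(\omega)\la T^{-1/2}.
\end{equation}

\emph{Counting pairs.} For \eqref{Ebd} it suffices to show that $\la\nu^{1/2}N_0^{3/2}$ pairs satisfy \eqref{close}. This is clear for $n=n'$. Otherwise let $r=n-n'=\omega(\sqrt n+\sqrt{n'})$. Then
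\[
|Nr|\ll|N\omega|\nu^{1/2}\la E_0:=\nu^{1/2}T^{3/2}T_1^{-3}\ll H^{3/8}.
\]
Fix $r$. The gradient of $n\mapsto z(\sqrt n-\sqrt{n-r})$ is $-\omega/(2\sqrt n\sqrt{n'})$. Its norm is $\gg|Nr|\nu^{-3/2}$, so one of the three partial derivatives is $\gg|Nr|^{1/3}\nu^{-1/2}$. The function is algebraic of bounded degree. So on each of the $O(N_0^2)$ lattice lines in that coordinate direction, the admissible $n$ lie in $O(1)$ intervals of length $\la T^{-1/2}\nu^{1/2}|Nr|^{-1/3}$. Summing over $r$, the number of pairs is
\[
\la N_0^2\big(E_0+T^{-1/2}\nu^{1/2}E_0^{2/3}\big)=\nu^{1/2}N_0^{3/2}\Big(\frac{T^2}{GT_1^3}+\frac{E_0^{2/3}}G\Big)\ll\nu^{1/2}N_0^{3/2}.\qedhere
\]
\end{proof}

\subsection{Decomposition}
Separate the primes in $F$ by a Fourier series for $h$, and split each into smooth dyadic ranges. In ranges beyond $P^{1/8}$ replace the primes by $\Lambda_K/\log N$. Lemma \ref{squares} shows that this changes the sum against $b'$ acceptably, and the same is clear for the main term. Apply Heath-Brown's identity and Mellin inversion in those ranges. Since $\tilde\Phi\ll(Y/X^2)(\log X)^{O(1)}$, it suffices to prove that
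\begin{equation}\label{prod}
\int_{\mathcal F}|\kappa(\chi_0)|\prod_i|F_i(\chi)|\,d\chi\ll P(\log X)^{-A}\qquad\text{for every }A.
\end{equation}
Here there are $O(1)$ Dirichlet polynomials $F_i$, of lengths $\asymp P^{t_i}$, with $t_1\ge t_2\ge\cdots$ and $\sum t_i=1$. Apart from twists by $N^{iv}$ with $v\la1$, the coefficients are smooth, or are $\mu_K$ or the indicator of the primes on an interval, with a smooth weight. They are smooth if $t_i>1/7$.

By Lemma \ref{moments} and Mellin inversion, a smooth factor satisfies
\begin{equation}\label{smoothmom}
\int_{\mathcal F}|F_i|^2\preceq P^{t_i+\gamma},\qquad\int_{\mathcal F}|F_i|^4\preceq P^{2t_i+3\gamma/2}.
\end{equation}
Put $\gamma'=1/3-\sigma>\gamma+\sigma$. There are three cases.

\emph{Case 1: $t_1\ge\gamma'$.} The Cauchy--Schwarz inequality, \eqref{mvt} and \eqref{smoothmom} give the bound $\preceq P^{1/2+\gamma}+P^{1-\sigma/2}$.

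\emph{Case 2: $t_1+t_2+t_3\ge3/4-\sigma$.} Apply H\"older's inequality to $F_1$, $F_2$, $F_3$ and the product of the rest. Use \eqref{smoothmom} for each of the first three that is smooth, as $F_1$ is. For the others apply \eqref{mvt} to the square. The result is $\preceq P^{1-(1-3\gamma)/8+\sigma/2}$.

\emph{Case 3: neither holds.} We claim that there are two disjoint groups of factors, each of total exponent at least $\gamma'$, leaving a total of at least $\sigma$. If $t_3\le1/6$, start from $t_1$ and $t_2$ and add further factors to each until it reaches $\gamma'$. Both groups are then below $1/2-\sigma$. If $t_3>1/6$, take $\{t_2,t_3\}$ as one group, and add $t_4,t_5,\dots$ to $t_1$ until it reaches $\gamma'$. If $t_4$ suffices, at least $\sigma$ is left, as $t_4<1/4$. If not, the two groups total less than $2\gamma'-t_1+t_2+t_3<11/12$. This proves the claim.

Let $G_1,G_2$ be the products over the two groups, and let $F_0$ be a leftover factor with $t_0\gg\sigma$. Bound the other leftover factors trivially. Put $k=\lceil1/t_0\rceil$ and $\iota=\sigma/(8k)$. By \eqref{mvt}, the $\chi$ with $|F_0|\le P^{t_0-\iota}$ contribute $\preceq P^{1-\iota}$.

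The integral over the other $\chi$ is bounded by a sum over a spaced set of them. By \eqref{mvt} for $F_0^k$, this set has $\preceq P^{\sigma/4}$ elements. Let $M\gg P^{\gamma'}$ be the length of $G_i$. The Hal\'asz--Montgomery inequality, with the convexity bound $L(\frac12,\chi\bar\chi')\preceq P^{\gamma/2}$, gives
\[
\sum_\chi|G_i(\chi)|^2\ll M(\log X)^{O(1)}\big(M+R^{O(1)}P^{\sigma/4+\gamma/2}M^{1/2}\big)\ll M^2(\log X)^{O(1)}.
\]
So it suffices that $\kappa(\chi_0)F_0(\chi)\ll P^{t_0}(\log X)^{-A}$ for every $A$. If $N\mathfrak f$ exceeds a large power of $\log X$, this follows from the bound for $\kappa$. Otherwise it is the standard consequence of Siegel's theorem and Coleman's zero-free region \cite{Col}. Namely, suppose $\chi\ne N^{it}$ has $N\mathfrak f\le(\log X)^{O(1)}$ and frequency $\ll X^{O(1)}$, and $M\le X^{O(1)}$ exceeds a fixed positive power of $X$. Then the sums of $\chi$, $\mu_K\chi$ and $\Lambda_K\chi$ over norms up to $M$ are $\ll M\exp(-(\log X)^{1/4})$; compare the last subsection of \cite{Li}. This proves \eqref{prod} and Proposition \ref{pM}. \qed

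\section{Proof of Theorem \ref{thm3}}\label{sec:grh}
Let $\gamma<1/2$, so that $Q$ is a positive power of $X$. Write $a=\sum_{c\le2Q}r_c(z)W\Delta_c$, and expand each term in Hecke characters as in \S\ref{sec:exp}. Prime powers not coprime to $c$ contribute $\la1$ in total. By \eqref{series}, the lines $\{N^{it}\}$ contribute $\sigma_0\mathcal W+O(X^{1+\epsilon}YQ^{-1/2})$ to $\sum\Lambda_K((n))a(n)$. Here we use $\kappa_c(1)\la c^{-2}$, and that $\int w_3(z/Q^2)\Delta_c(z)\,dz-1$ is negligible for $c\le Q^{1/2}$.

For every other character, the hypothesis bounds the sum of $\Lambda_K\chi$ over norms $\asymp P$ by $\la X^{3/2}$. We have $\sum_{\chi_0}|\kappa_c(\chi_0)|\la c^{3/2}$. For each $\chi_0$, Plancherel's theorem with \eqref{freq} and \eqref{norms} gives
\[
\int|\widetilde{W\Delta_c}|\,d\chi\la\Big(\frac{XY}{(cQ)^2}\cdot\frac Y{X^2cQ}\Big)^{1/2}=\frac Y{X^{1/2}(cQ)^{3/2}}.
\]
Summing over $c\le2Q$, these characters contribute $\la XYQ^{-1/2}$. Thus \eqref{smooth} holds, and \eqref{asymp} follows as before. \qed

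\end{document}
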